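# The Lenstra constant is at most quadratic in the degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Lenstra constant $M(K)$ of a number field $K$ of degree $d$ is the largest size of a set of integers of $K$ whose pairwise differences are units. The best known asymptotic upper bound was Lenstra's $2^d$, from 1977. We prove $M(K)=O(d^2)$. More generally, in characteristic zero, if a sumset $A+B$ lies in a multiplicative group of rank $r$, then $\min(|A|,|B|)=O((r+1)^2)$. It follows, without the Riemann hypothesis, that Lenstra's two explicit criteria for norm-Euclidean fields hold for only finitely many fields. We also give applications to orbits of rational maps, prime factors of sumsets, and iterated product sets.

## 1. Introduction

The constants in $O(\cdot)$ and $\ll$ are absolute and effectively computable, except for any dependence shown by a subscript.

### 1.1 The problem

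Let $K$ be a number field of degree $d$ and discriminant $\Delta_K$, with $r_1$ real and $r_2$ complex places. Lenstra [L] introduced $M(K)$ and proved that $K$ is norm-Euclidean if

$$M(K)>\frac{d!}{d^d}\Big(\frac4\pi\Big)^{r_2}|\Delta_K|^{1/2}
\quad\text{or}\quad
M(K)>\sigma_d\,(d/2)!\,\Big(\frac4{\pi d}\Big)^{d/2}|\Delta_K|^{1/2}. \tag{1}$$

Here $\sigma_d\sim (d/e)2^{-d/2}$ is Rogers' sphere-packing bound.

How fast can $M(K)$ grow with $d$? Reduction modulo a prime above $2$ gives $M(K)\le 2^d$ [L]. The best known examples, due to Leutbecher and Niklasch [LN], give $M(K)\ge 2d+O(1)$ for infinitely many $d$. In August 2026, Boutros, Cascudo, Cramer, van Gent and Xing [BCCGX] drew attention to this gap, which also matters in cryptography. They reported knowing no stronger asymptotic upper bound.

We show that the growth is polynomial.

**Theorem 1.** *Every number field satisfies $M(K)\ll (r_1+r_2)^2\le d^2$.*

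Lenstra observed that, under the generalized Riemann hypothesis, (1) fails in large degree. Pertile and Starichkova [PS] made this explicit, and noted that the unconditional discriminant bounds are too weak without a better bound for $M(K)$. Theorem 1 removes the hypothesis.

**Corollary 2.** *Only finitely many number fields satisfy either inequality in (1).*

Theorem 1 is a special case of a result on cross ratios. For disjoint subsets $A,B$ of a projective line, and $a,a'\in A$, $b,b'\in B$, put

$$[a,a';b,b']=\frac{(a-b)(a'-b')}{(a-b')(a'-b)},$$

with the usual convention at infinity.

**Theorem 3.** *Let $F$ be a field of characteristic zero, and let $A,B\subset\mathbb P^1(F)$ be disjoint finite sets. If the cross ratios $[a,a';b,b']$ generate a subgroup of $F^\times$ of rank at most $r$, then*

$$\min(|A|,|B|)\ll (r+1)^2 .$$

In particular, this bound holds whenever $A+B$ lies in a multiplicative group of rank $r$: apply the theorem to $A$ and $-B$. The best previous bound I know in this generality is $2^{O(r+1)}$, from the theorem of Beukers and Schlickewei [BS] on unit equations. The minimum cannot be replaced by the maximum, because the larger summand can be superpolynomial in $r$ [EST].

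### 1.2 Further consequences

**Orbits.** Let $S$ be a set of $s$ places of $K$ containing the archimedean ones. Consider a rational map over $K$ with good reduction outside $S$. Morton and Silverman [MS1] bounded the length of its $K$-rational cycles by $(O(s\log 2s))^{4d}$. Canci and Paladino [CP] bounded the size of its finite $K$-rational orbits by

$$\max\big\{(2^{16s-8}+3)(12s\log 5s)^d,\ (12(s+2)\log(5s+5))^{4d}\big\}.$$

We obtain polynomial bounds that depend on $s$ alone.

**Corollary 4.** *Let $\phi\in K(z)$ be nonconstant, with good reduction outside $S$. Every cycle of $\phi$ in $\mathbb P^1(K)$ has length $O(s^2)$. Every finite forward orbit in $\mathbb P^1(K)$ has $O_\varepsilon(s^{2+\varepsilon})$ elements, for each $\varepsilon>0$.*

**Prime factors of sumsets.** Let $\omega(m)$ be the number of distinct prime factors of $m$. Erdős and Turán [ET] proved $\omega\big(\prod_{a,a'\in A}(a+a')\big)\gg\log|A|$ for sets of positive integers. An AI-generated proof raising this to $|A|^{1/2}$ was reported in 2026 (Erdős Problem 126; see [AB]).

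For two sets with $|A|\ge|B|\ge2$, the best bounds I know are $\gg\log |A|$. These are due to Győry, Stewart and Tijdeman [GST] for $a+b$, and to Győry, Sárközy and Stewart [GSS] for $ab+1$.

**Corollary 5.** *For finite sets $A,B$ of positive integers with $|A|\ge|B|\ge2$,*

$$\omega\Big(\prod_{a\in A,\,b\in B}(a+b)\Big)\gg|B|^{1/2},\qquad
\omega\Big(\prod_{a\in A,\,b\in B}(ab+1)\Big)\gg|B|^{1/2}.$$

**Product sets.** Write $X^{(k)}$ for the $k$-fold product set of $X$. Balog, Roche-Newton and Zhelezov [BRZ] conjectured that $|(A-A)^{(k)}|\gg_k|A|^{f(k)}$ for real sets $A$, with $f(k)\to\infty$. Hanson, Roche-Newton and Senger [HRS] proved this. The earlier general bounds I know have $f(k)=O(\log k)$.

**Corollary 6.** *If $A,B\subset\mathbb C$ each have $n$ elements, then $|(A+B)^{(k)}|\gg_k n^{k/2}$.*

The example $A=B=\{1,\dots,n\}$ shows that this exponent is within a factor $2$ of optimal.

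### 1.3 Method and credit

Our setting is that of the argument of Győry, Hajdu and Sárközy [GHS] on the indecomposability of smooth numbers, which has its roots in [GST]. Suppose that all the sums $a+b$, or all the shifted products $ab-1$, lie in a finitely generated group. They eliminate $b$ between two rows of this array and obtain a unit equation. Its coefficients involve the uncontrolled difference $a_2-a_1$, but the number of solutions is bounded in terms of the rank alone.

Two rows cannot give a polynomial bound. We use a similar two-row relation, identity (2) below, only to compare heights. We then eliminate among many rows at once, using Cauchy's determinant. The uncontrolled differences within $A$ and within $B$ cancel in a quotient of four determinants. As a result, certain products of $n^2/4$ cross ratios have unexpectedly small height. At each place, however, one of these products must be far from absolute value $1$. In a group of small rank these two facts conflict.

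Several ingredients are familiar. Lemma 7 is Auerbach's maximal-volume argument. Lemma 10 is the standard random dyadic grid. Combining a determinant with the product formula is classical in lower bounds for heights. As I recall it, the proof reported in [AB] uses nested residue classes and positivity, and Lemma 9 is in that spirit.

## 2. Preliminaries

Sections 2–6 prove Theorem 3. By passing to subsets, we may assume that $|A|=|B|=n$, where $n$ is even and $n\ge10^{9}$. After a Möbius transformation, $X=A\cup B$ does not contain $\infty$.

Consider the $\mathbb Q$-algebra generated by $X$ and the inverses of all its nonzero differences. Its quotient by a maximal ideal is a number field $K$. The points stay distinct in this quotient, and the rank of the group of cross ratios cannot increase. So we may assume $X\subset K$. Let $\Gamma\subset K^\times$ be the group generated by the cross ratios.

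For a place $v$ of $K$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value of $\mathbb Q$. Write

$$\int f(v)\,dv=\sum_v\frac{[K_v:\mathbb Q_v]}{[K:\mathbb Q]}\,f(v).$$

The archimedean places have total mass $1$. Put $\epsilon_v=1$ at these places and $\epsilon_v=0$ elsewhere.

The height of $x\in K$ is $h(x)=\int\log^+|x|_v\,dv$. It satisfies $h(xy)\le h(x)+h(y)$ and $h(x\pm1)\le h(x)+\log2$. For $x\ne0$, the product formula $\int\log|x|_v\,dv=0$ gives

$$h(1/x)=h(x),\qquad \int\big|\log|x|_v\big|\,dv=2h(x).$$

The rank enters only through the next lemma, which is used twice.

**Lemma 7.** *For every finite nonempty $T\subset\Gamma$,*

$$\int\max_{t\in T}\big|\log|t|_v\big|\,dv\le 2r\max_{t\in T}h(t).$$

*Proof.* The vectors $\lambda(t)=(\log|t|_v)_v$, for $t\in T$, span a real vector space of dimension $q\le r$. The case $q=0$ is trivial. Otherwise choose $t_1,\dots,t_q\in T$ to maximize $|\det(\lambda(t_1),\dots,\lambda(t_q))|$, computed in a fixed basis of this space.

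By Cramer's rule, each $\lambda(t)$ is a combination of the $\lambda(t_i)$ with coefficients in $[-1,1]$. Hence $\big|\log|t|_v\big|\le\sum_i\big|\log|t_i|_v\big|$ for all $t\in T$ and all $v$. Take the maximum over $t$ and integrate. ∎

The symbol $\mathbb E$ denotes an average over independent uniform $a,a'\in A$ and $b,b'\in B$. For $\ell:A\times B\to\mathbb R$, define

$$\|\ell\|=\max_{f,g}\big|\mathbb E\, f(a)\ell(a,b)g(b)\big|,$$

where $f:A\to[-1,1]$ and $g:B\to[-1,1]$ have mean zero. This seminorm is at most $\mathbb E|\ell|$. It does not change if we add to $\ell$ a function of $a$ alone or of $b$ alone.

Since $n$ is even, the extreme points of the set of admissible $f$ take only the values $\pm1$, and likewise for $g$. So the maximum is attained with $f=2\cdot1_I-1$ and $g=2\cdot1_J-1$ for some sets with $|I|=|J|=n/2$.

We will compare the quantities

$$H=\mathbb E\,h([a,a';b,b']),\qquad \kappa=\int\kappa_v\,dv,\quad\text{where }\ \kappa_v=\big\|\log|a-b|_v\big\| .$$

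## 3. An upper bound for $\kappa$

Choose $a_0\in A$ and $b_0\in B$ so that the numbers $c(a,b)=[a,a_0;b,b_0]\in\Gamma$ satisfy $\mathbb E\,h(c(a,b))\le H$. Direct calculation gives

$$c(a,b)-1=\frac{a-a_0}{a-b_0}\cdot\frac{b-b_0}{a_0-b}.$$

Therefore, for $a_1\in A\setminus\{a_0\}$ and $b_1\in B\setminus\{b_0\}$,

$$c(a,b)-1=\frac{c(a,b_1)-1}{c(a_1,b_1)-1}\,\big(c(a_1,b)-1\big). \tag{2}$$

As $b$ varies, this is the unit equation relating the rows $a$ and $a_1$. It implies

$$h(c(a,b))\le h(c(a,b_1))+h(c(a_1,b))+h(c(a_1,b_1))+4\log2. \tag{3}$$

A *matching* is a set $\pi\subset A\times B$ in which no element of $A$ or $B$ occurs twice. Put $c(\pi)=\prod_{(a,b)\in\pi}c(a,b)\in\Gamma$. Summing (3) over $\pi$ and averaging over $a_1,b_1$ gives

$$h(c(\pi))\le\frac{2n^2H}{n-1}+\frac{n^3H}{(n-1)^2}+4n\log 2\le4n(H+1).$$

Define

$$\mu_v=\max_\pi\big|\log|c(\pi)|_v\big|+\epsilon_v\,n\log n,\qquad\mu=\int\mu_v\,dv.$$

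By Lemma 7,

$$\mu\le8rn(H+1)+n\log n. \tag{4}$$

For nonempty $I\subset A$ and $J\subset B$ of equal size, put

$$D(I,J)=\det\big(c(a,b)^{-1}\big)_{a\in I,\,b\in J},\qquad P(I,J)=\prod_{a\in I,\,b\in J}(a-b).$$

The sign of the determinant will not matter. Recall Cauchy's formula:

$$\det\Big(\frac1{x_i-y_j}\Big)=\pm\frac{\prod_{i<j}(x_i-x_j)(y_i-y_j)}{\prod_{i,j}(x_i-y_j)}. \tag{5}$$

The matrix $(c(a,b)^{-1})$ is obtained from $(1/(a-b))$ by scaling rows and columns by nonzero factors. Hence

$$D(I,J)=\pm\frac{U(I)V(J)}{P(I,J)}\ne0, \tag{6}$$

where $U(I)$ depends only on $I$, and $V(J)$ depends only on $J$.

On the other hand, $D(I,J)$ is a sum of at most $n^n$ terms $\pm c(\pi)^{-1}$. Since $\mu_v\ge0$, this gives

$$\log|D(I,J)|_v\le\mu_v\ \text{ for all }v,\qquad h(D(I,J))\le\mu. \tag{7}$$

**Lemma 8.** $n^2\kappa\le8r\mu$.

*Proof.* Let $|I|=|J|=n/2$, and put $I'=A\setminus I$ and $J'=B\setminus J$. Define

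$$R(I,J)=\frac{P(I,J)P(I',J')}{P(I,J')P(I',J)}.$$

Choose bijections $a\mapsto a'$ from $I$ to $I'$ and $b\mapsto b'$ from $J$ to $J'$. Then $R(I,J)=\prod_{a\in I,\,b\in J}[a,a';b,b']$, so $R(I,J)\in\Gamma$.

When we substitute (6), the factors $U$ and $V$ cancel:

$$R(I,J)=\pm\frac{D(I,J')D(I',J)}{D(I,J)D(I',J')}.$$

Thus $h(R(I,J))\le4\mu$ by (7). By the remark on extreme points in Section 2,

$$n^2\kappa_v=\max_{I,J}\big|\log|R(I,J)|_v\big|.$$

Now apply Lemma 7 to the set of all $R(I,J)$. ∎

## 4. A lower bound for $\kappa$

For $\ell:A\times B\to\mathbb R$, write

$$\partial\ell=\ell(a,b)+\ell(a',b')-\ell(a,b')-\ell(a',b).$$

**Lemma 9.** *Let $\rho$ be an ultrametric on $X$, and let $\ell(a,b)=-\log\rho(a,b)$. Then $\mathbb E|\partial\ell|\le132\,\|\ell\|$.*

*Proof.* Let $\rho_0>\rho_1>\cdots$ be the positive values of $\rho$. Then

$$\ell(a,b)=-\log\rho_0+\sum_{i\ge1}\log(\rho_{i-1}/\rho_i)\,1_{\rho(a,b)\le\rho_i}.$$

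So, up to a constant,

$$\ell(a,b)=\sum_Y w_Y1_Y(a)1_Y(b),\qquad w_Y\ge0,$$

where $Y$ runs over a finite list of balls. Any two of these balls are nested or disjoint.

Replacing a set $Y$ by $X\setminus Y$ changes $\ell$ by a function of $a$ plus a function of $b$. This affects neither side of the desired inequality. After any such replacements, any two sets in the list are nested, are disjoint, or have union $X$.

Put $\alpha_Y=|Y\cap A|/n$ and $\beta_Y=|Y\cap B|/n$. By taking complements, we may arrange that each $Y$ is of one of two types:

- *light*, meaning $\alpha_Y\le\frac12$ and $\beta_Y\le\frac12$;
- *mixed*, meaning $\alpha_Y<\frac12<\beta_Y$.

Let

$$\Lambda=\sum_{Y\text{ light}}w_Y\alpha_Y\beta_Y,\qquad \Lambda'=\sum_{Y\text{ mixed}}w_Y\alpha_Y(1-\beta_Y).$$

Since $\partial\ell=\sum_Yw_Y(1_Y(a)-1_Y(a'))(1_Y(b)-1_Y(b'))$, we have

$$\mathbb E|\partial\ell|\le4\sum_Yw_Y\alpha_Y(1-\alpha_Y)\beta_Y(1-\beta_Y)\le4(\Lambda+\Lambda'). \tag{8}$$

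*Light sets.* A light set has at most $n$ elements, so two light sets with union $X$ are disjoint. Hence the distinct maximal light sets $Z_1,\dots,Z_m$ in the list are pairwise disjoint.

Let $\psi=\sum_i\pm1_{Z_i}$, with independent random signs. Let $f$ and $g$ be the restrictions of $\psi$ to $A$ and $B$, each with its mean subtracted. Then $|f|,|g|\le2$. Averaging $\mathbb E f(a)\ell(a,b)g(b)$ over the signs gives

$$4\|\ell\|\ge\sum_Yw_Y\sum_i\operatorname{Cov}_A(1_{Z_i},1_Y)\operatorname{Cov}_B(1_{Z_i},1_Y),$$

where the covariances refer to the uniform measures on $A$ and $B$.

If $Z_i$ and $Y$ are nested, both covariances are nonnegative. If they are disjoint or have union $X$, both are nonpositive. So every term is nonnegative. Each light $Y$ lies in some $Z_i$, and for that $i$ the product of covariances is

$$\alpha_Y(1-\alpha_{Z_i})\,\beta_Y(1-\beta_{Z_i})\ge\tfrac14\alpha_Y\beta_Y.$$

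Therefore $\Lambda\le16\|\ell\|$.

*Mixed sets.* Any two mixed sets share a point of $B$ and miss a common point of $A$. So the mixed sets form a chain. We can therefore choose $I\subset A$ and $J\subset B$, both of size $n/2$, such that $Y\cap A\subset I$ and $J\subset Y$ for every mixed $Y$.

Take $f=2\cdot1_I-1$ and $g=2\cdot1_J-1$. A mixed set contributes exactly $w_Y\alpha_Y(1-\beta_Y)$ to $\mathbb E f(a)\ell(a,b)g(b)$. A light set contributes at least $-w_Y\alpha_Y\beta_Y$. Thus $\|\ell\|\ge\Lambda'-\Lambda$, and so $\Lambda'\le17\|\ell\|$.

The lemma now follows from (8). ∎

**Lemma 10.** *If $X\subset\mathbb C$, there is an ultrametric $\rho$ on $X$ with*

$$\mathbb E\big|\log\rho(a,b)-\log|a-b|\big|\le3.$$

*Proof.* Choose an integer $L$ with $2^L\ge\operatorname{diam}X$, and choose $z$ uniformly in the square $[0,2^L)^2$. For each integer $j\le L$, partition $\mathbb C$ into half-open squares of side $2^j$ with corners in $z+2^j\mathbb Z[i]$. At level $L+1$, use the partition with a single cell.

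For $x\ne y$, put $\rho(x,y)=2^j$, where $j$ is the lowest level at which $x$ and $y$ share a cell. The partitions are nested, so $\rho$ is an ultrametric. Also $\rho(x,y)\ge|x-y|/\sqrt2$.

For every integer $j$, the probability that $\rho(x,y)>2^j$ is at most $\sqrt2\,|x-y|\,2^{-j}$. Hence $\rho(x,y)>e^u|x-y|$ with probability at most $3e^{-u}$. The expected value of $\big|\log(\rho(x,y)/|x-y|)\big|$ is therefore at most

$$\tfrac12\log2+\int_0^\infty\min(1,3e^{-u})\,du=\tfrac12\log2+1+\log3<3.$$

Average over $A\times B$ and fix a suitable $z$. ∎

Let $\ell_v(a,b)=-\log|a-b|_v$. At a finite place, Lemma 9 gives $\mathbb E|\partial\ell_v|\le132\kappa_v$. At an archimedean place, Lemmas 9 and 10 give $\mathbb E|\partial\ell_v|\le132(\kappa_v+3)+12$.

Since $\partial\ell_v=-\log|[a,a';b,b']|_v$, integrating over $v$ yields

$$2H\le132\kappa+408. \tag{9}$$

## 5. A gain at the archimedean places

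Inequality (9) says nothing when $H$ is small. The next lemma covers that case. Put $k=\lfloor n/10^8\rfloor\ge10$.

**Lemma 11.** $\binom k2\log2\le\mu+n^2\kappa$.

*Proof.* We show that every archimedean place $v$ satisfies

$$\log|D(A,B)|_v\le\mu_v+n^2\kappa_v-\tbinom k2\log2. \tag{10}$$

The lemma then follows from the product formula for $D(A,B)\neq0$, using (7) at the finite places.

Use $v$ to regard $X$ as a subset of $\mathbb C$. Take a closed disc of least radius containing at least $2k$ points of $A$. An affine change of coordinate alters neither $c(a,b)$ nor $\kappa_v$, so we may assume this disc is $|z|\le1$.

The disc $|z|\le1000$ is covered by $4\cdot10^6$ unit squares. Each square lies in a disc of radius less than $1$, so it contains fewer than $2k$ points of $A$. Thus at most $8\cdot 10^6k<n/10$ points of $A$ lie in $|z|\le1000$. In particular, $A$ has at least $2k$ points in each of the regions $|z|\le1$ and $|z|>1000$.

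We use the following estimate. If $t>0$, $|x|,|x'|\le t$ and $|y|,|y'|\ge10t$, then

$$\frac{|x-x'|\,|y-y'|}{|x-y|\,|x'-y'|}\le\frac{2t(|y|+|y'|)}{0.81\,|y|\,|y'|}\le\frac{0.4}{0.81}<\frac12. \tag{11}$$

*Case 1: $B$ has at least $k$ points in $|z|\le10$ and at least $k$ points in $|z|\ge100$.*

Choose $k$-element sets $I_1\subset A$ and $J_1\subset B$ in $|z|\le10$. Choose $k$-element sets $I_2\subset A$ and $J_2\subset B$ in $|z|\ge100$. By (11), $|[a,a';b,b']|\le\frac12$ whenever $a\in I_1$, $a'\in I_2$, $b\in J_1$ and $b'\in J_2$.

Take $f=1_{I_1}-1_{I_2}$ and $g=1_{J_1}-1_{J_2}$. Then $\sum_{a,b}f(a)g(b)\log|a-b|$ is a sum of $k^2$ terms $\log|[a,a';b,b']|$ of this kind. Hence $n^2\kappa_v\ge k^2\log2$. Together with (7), this proves (10).

*Case 2: one of these two regions contains fewer than $k$ points of $B$.*

If it is the region $|z|\le10$, let $I$ consist of $2k$ points of $A$ in $|z|\le1$, and put $B^*=B\cap\{|z|>10\}$. Otherwise, let $I$ consist of $2k$ points of $A$ in $|z|>1000$, and put $B^*=B\cap\{|z|<100\}$. In either case $|B\setminus B^*|<k$.

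For $I_0=\{x_1,\dots,x_k\}\subset I$ and $J_0=\{y_1,\dots,y_k\}\subset B^*$, formulas (5) and (11) give

$$|D(I_0,J_0)|=\prod_i|c(x_i,y_i)|^{-1}\prod_{i<j}\frac{|x_i-x_j|\,|y_i-y_j|}{|x_i-y_j|\,|x_j-y_i|}\le2^{-\binom k2}\prod_i|c(x_i,y_i)|^{-1}. \tag{12}$$

Take the Laplace expansion of $D(A,B)$ along the rows $I$. Each minor $D(I,J)$ that occurs has at least $k$ columns in $B^*$. Expand it along $k$ such columns, and expand all complementary minors completely.

This writes $D(A,B)$ as a sum of $n!/k!\le n^n$ terms $\pm D(I_0,J_0)c(\pi)^{-1}$. Here $I_0,J_0$ are as in (12), and $\pi$ matches $A\setminus I_0$ with $B\setminus J_0$. The pairs $(x_i,y_i)$ together with $\pi$ again form a matching. So (12) gives

$$\log|D(A,B)|_v\le\mu_v-\tbinom k2\log2,$$

which proves (10). ∎

## 6. Proof of Theorem 3

Lemma 11 gives $n^2\ll\mu+n^2\kappa$. Combining this with (9), then Lemma 8, and then (4), we obtain

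$$n^2(H+1)\ll\mu+n^2\kappa\ll(r+1)\mu\ll(r+1)(r+\log n)\,n\,(H+1).$$

Cancelling $n(H+1)$ gives

$$n\ll(r+1)(r+\log n)\le(r+1)^2+(r+1)\sqrt n.$$

Hence $n\ll(r+1)^2$. ∎

## 7. Proofs of the consequences

**Proof of Theorem 1.** Take a set of $M(K)$ integers with unit differences. Split it into two parts, each of size at least $\lfloor M(K)/2\rfloor$. All the cross ratios lie in $\mathcal O_K^\times$, which has rank $r_1+r_2-1$. Apply Theorem 3. ∎

**Proof of Corollary 2.** By Stirling's formula, the asymptotic for $\sigma_d$, and $e^2<\pi e$, either inequality in (1) implies

$$|\Delta_K|^{1/d}\le(\pi e+o(1))\,M(K)^{2/d}\qquad(d\to\infty).$$

By Theorem 1, the right side is $\pi e+o(1)$, and $\pi e<9$. But unconditionally $|\Delta_K|^{1/d}\ge4\pi e^\gamma-o(1)$, where $\gamma$ is Euler's constant [O, (2.5)], and $4\pi e^\gamma>22$.

So $d$ is bounded. Then (1) bounds $|\Delta_K|$, and Hermite's theorem leaves finitely many fields. ∎

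**Proof of Corollary 4.** For a prime $\mathfrak p\notin S$ and points $x=(x':x'')$, $y=(y':y'')$ of $\mathbb P^1(K)$, put

$$\delta_{\mathfrak p}(x,y)=v_{\mathfrak p}(x'y''-x''y')-\min(v_{\mathfrak p}(x'),v_{\mathfrak p}(x''))-\min(v_{\mathfrak p}(y'),v_{\mathfrak p}(y'')).$$

We use two standard facts [MS2, Propositions 5.1 and 5.2]:

$$\delta_{\mathfrak p}(x,z)\ge\min(\delta_{\mathfrak p}(x,y),\delta_{\mathfrak p}(y,z)),\qquad\delta_{\mathfrak p}(\phi(x),\phi(y))\ge\delta_{\mathfrak p}(x,y).$$

Directly from the definition,

$$v_{\mathfrak p}([a,a';b,b'])=\delta_{\mathfrak p}(a,b)+\delta_{\mathfrak p}(a',b')-\delta_{\mathfrak p}(a,b')-\delta_{\mathfrak p}(a',b). \tag{13}$$

Let $x_i=\phi^i(x_0)$ be a finite orbit, with a tail of length $t$ and a cycle of length $N$. We claim that for $i\ge0$ and $m\ge1$,

$$\delta_{\mathfrak p}(x_i,x_{i+m})=\delta_{\mathfrak p}(x_i,x_{i+g}),\qquad\text{where } g=\gcd(m,N). \tag{14}$$

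Fix a real number $\lambda$, and write $i\sim j$ if $\delta_{\mathfrak p}(x_i,x_j)\ge\lambda$. This is an equivalence relation, and $i\sim j$ implies $i+1\sim j+1$. So $i\sim i+g$ implies $i\sim i+m$.

Conversely, suppose $i\sim i+m$. Then $i\sim i+um$ and $i+g\sim i+g+u'm$ for all integers $u,u'\ge0$. Choose $u,u'\ge t$ with $um\equiv g+u'm\pmod N$. Then $x_{i+um}=x_{i+g+u'm}$, so $i\sim i+g$. As $\lambda$ was arbitrary, (14) follows.

*The cycle.* For $i,j\ge t$, the sequence $u\mapsto\delta_{\mathfrak p}(x_{i+u},x_{j+u})$ is nondecreasing and periodic, hence constant. By (14), the vector $(\delta_{\mathfrak p}(x_i,x_j))_{\mathfrak p\notin S}$ for distinct points of the cycle therefore depends only on $\gcd(j-i,N)$. It takes at most $\tau(N)$ values, where $\tau$ is the divisor function.

Split the cycle into two sets of size at least $\lfloor N/2\rfloor$. The $S$-units have rank $s-1$, so by (13) the cross ratios generate a group of rank at most $s-1+\tau(N)$. Theorem 3 gives $N\ll(s+\tau(N))^2$. Since $\tau(N)\ll N^{1/4}$, we get $N\ll s^2$.

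*The tail.* We may assume $t\ge2N$. Put $L=N\lfloor t/(2N)\rfloor$, so that $t/4\le L\le t/2$. For each prime $p\mid N$, choose a set $U_p$ of $\lfloor p/2\rfloor$ residues modulo $p$. Let

$$A=\{x_i:0\le i<L,\ i\bmod p\in U_p\text{ for all }p\mid N\},$$

$$B=\{x_j:L\le j<2L,\ j\bmod p\notin U_p\text{ for all }p\mid N\}.$$

These sets are disjoint. By the Chinese remainder theorem, each has at least $3^{-\omega(N)}L$ elements.

For $x_i\in A$ and $x_j\in B$, we have $j>i$ and $\gcd(j-i,N)=1$. By (14), $\delta_{\mathfrak p}(x_i,x_j)$ does not depend on $j$. By (13), all the cross ratios are $S$-units. Theorem 3 now gives $t\ll3^{\omega(N)}s^2\ll_\varepsilon s^{2+\varepsilon}$. ∎

**Proof of Corollary 5.** Apply Theorem 3 to $A$ and $\{-b:b\in B\}$, and then to $A$ and $\{-1/b:b\in B\}$. The cross ratios are, respectively,

$$\frac{(a+b)(a'+b')}{(a+b')(a'+b)}\qquad\text{and}\qquad\frac{(ab+1)(a'b'+1)}{(ab'+1)(a'b+1)}.$$

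In each case they lie in the group generated by the primes dividing the corresponding product. There is at least one such prime, so the bounds follow. ∎

**Proof of Corollary 6.** We may assume $n$ is large. Choose disjoint sets $A'\subset A$ and $B'\subset-B$ of size $\lfloor n/2\rfloor$. By Theorem 3, the set $A'-B'\subset A+B$ generates a multiplicative group of rank $q\gg\sqrt n$. It therefore contains $q$ multiplicatively independent elements. These have $\binom{q+k-1}{k}\ge q^k/k!$ distinct $k$-fold products. ∎

## 8. The exponent

I have not determined the best exponent in Theorem 1 or Theorem 3. In both it lies between $1$ and $2$.

Lowering it would need an argument that fails in positive characteristic. Over $\mathbb F_q(T)$, the estimates of Sections 3 and 4 hold without their archimedean terms. They give $n^2H\ll r^2nH$, and hence $n\ll r^2$ as soon as one cross ratio is nonconstant. This is sharp: split the $q^2$ polynomials of degree at most $1$ into two nearly equal sets. All their nonzero differences lie in a group of rank $q$.
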